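# Scaling limits of the two-dimensional stochastic heat equation beyond criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the mollified two-dimensional stochastic heat equation with a fixed coupling constant. Its logarithm solves the Kardar–Parisi–Zhang (KPZ) equation at strong coupling. For every positive coupling, we prove that the rescaled logarithm of the fundamental solution is tight as a continuous random field. Every limit point is nondegenerate, has independent increments in time, and obeys a max-plus composition law. These limits are analogues of the directed landscape in 2+1 dimensions. The KPZ scaling relation is shown to hold up to constants at all large times. The proof combines Gaussian convexity with a multiscale prediction of the position of the polymer.

## 1 Introduction

The stochastic heat equation (SHE) in the plane is studied through the regularization

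$$\frac{\partial X_\varepsilon}{\partial t}(x,t)=\frac{\Delta X_\varepsilon}{2}(x,t)+\Lambda^{1/2}X_\varepsilon(x,t)\,\xi_\varepsilon(x,t),\qquad x\in\mathbb R^2. \tag{1.1}$$

Here $\xi$ is space-time white noise, and $\xi_\varepsilon$ is its spatial convolution with $\varepsilon^{-2}\varrho(\varepsilon^{-1}\cdot)$ for a probability density $\varrho\in\mathscr C_c^\infty(\mathbb R^2)$. The logarithm of $X_\varepsilon$ solves the regularized KPZ equation [15].

The known limits of (1.1) require the coupling to vanish as $\Lambda\sim2\pi\lambda_0/\log\varepsilon^{-1}$. For $\lambda_0<1$, the fluctuations are Gaussian [7]. In a window around $\lambda_0=1$, the solutions converge to the critical stochastic heat flow [8, 23], whose semimartingale characteristics were determined by Y.-T. Chen [11]. As noted in [11], that analysis rests on tightness of the solutions and their covariation measures, and it does not extend to larger couplings.

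This paper treats a **fixed** coupling $\Lambda>0$. By Brownian scaling, this is the long-time problem for (1.1) with $\varepsilon=1$. For small $\Lambda$, the critical window corresponds to times of order $e^{4\pi/\Lambda}$, and we ask what happens at much later times. The expected answer is a random Hamilton–Jacobi evolution, the KPZ fixed point in 2+1 dimensions; see [3].

### 1.1 Overview of main results

Let $\sigma(T)$ stand for the size of the fluctuations of the height at time $T$. We rescale time by $T$, height by $\sigma(T)$, and space by $\sqrt{T\sigma(T)}$. Theorem 2.1 shows that every sequence $T\to\infty$ has a subsequence along which the logarithm of the fundamental solution converges to a continuous, nondegenerate field $\mathcal L$ satisfying

$$\mathcal L(s,x;t,y)=\max_{z\in\mathbb R^2}\,[\mathcal L(s,x;r,z)+\mathcal L(r,z;t,y)],\qquad s<r<t.$$

Theorem 2.2 identifies the scales. The polymer endpoint $B_T$ and the height satisfy

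$$\mathbf E|B_T|^2\asymp T\,\big[\operatorname{Var}\log X_1(0,T)\big]^{1/2}.$$

This is the KPZ scaling relation up to constants. The same theorem gives $\sigma(KT)\ge cK^\chi\sigma(T)$ for some $\chi>0$, uniformly in $T$. This uniformity is the main difficulty in the proof of tightness.

We do not prove that the limit is unique, and we do not identify the fluctuation exponent, which is numerically close to $0.24$ [19]. Our constants depend on $\Lambda$, so we make no claim about the critical flow itself.

### 1.2 Context and literature review

In 1+1 dimensions, the scaling limit is the directed landscape of Dauvergne, Ortmann and Virág [13]. Convergence of the KPZ equation was proved in [22, 24], using exact solvability. To our knowledge, no nondegenerate scaling limit has been constructed in 2+1 dimensions at fixed coupling, even along a subsequence. Work in this dimension includes the critical KPZ process [5], very strong disorder [16], and local extinction beyond the critical window [6].

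For general polymer models, concentration and convergence rates are known near the scale $T^{1/2}$ [1]. The KPZ relation was proved by Chatterjee [9] and by Auffinger and Damron [2] under assumptions on the exponents. For rotationally invariant first-passage percolation in the plane, Basu, Sidoravicius and Sly [4] proved scaling relations up to constants. We borrow from them the use of record scales.

Several other tools are taken from earlier work. Fractional moments and coarse graining are used as in [12, 16], and the Cameron–Martin bound on displacements is close to [17]. Lower tails from Gaussian convexity go back to Paouris and Valettas [20] and W.-K. Chen [10]. Our variance bound refines the argument of Newman and Piza [18].

**Frequently used notation.** The constants $C,c\in(0,\infty)$ depend only on $(\Lambda,\varrho)$ and may change from line to line. Primed constants may also depend on parameters specified where they are used. We write $x_\pm$ for positive and negative parts, and $P_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$.

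## 2 Statement of main theorems

### 2.1 The fundamental solution and its fluctuation scale

The energy of a continuous path $B$ is

$$\mathcal H_{s,t}(B)=\Lambda^{1/2}\int_s^t\!\!\int_{\mathbb R^2}\varrho(B_r-z)\,\xi(dz,dr)-\tfrac12\Lambda\|\varrho\|_2^2\,(t-s).$$

Let $E^B_0$ denote expectation for Brownian motion from $0$, and $E^{\rm br}$ expectation for the Brownian bridge from $(s,x)$ to $(t,y)$. Define

$$\gamma=\lim_{t\to\infty}\frac1t\,\mathbb E\log E_0^B\big[e^{\mathcal H_{0,t}}\big],\qquad Z(s,x;t,y)=e^{-\gamma(t-s)}P_{t-s}(y-x)\,E^{\rm br}\big[e^{\mathcal H_{s,t}}\big].$$

By the Feynman–Kac formula, $e^{\gamma(t-s)}Z$ is the fundamental solution of (1.1) with $\varepsilon=1$. It is positive and continuous on $\mathbb R^6_\uparrow=\{(s,x;t,y):s<t\}$, and it satisfies the Chapman–Kolmogorov equation. Set

$$Y(s,x;t,y)=\log\frac{Z(s,x;t,y)}{P_{t-s}(y-x)},\qquad Y_t=Y(0,0;t,0),\qquad h_t=\log\int Z(0,0;t,y)\,dy.$$

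If $X_1(\cdot,0)\equiv1$, then $\log X_1(0,t)$ has the law of $\gamma t+h_t$.

The polymer measure $\mu_t$ is Wiener measure from $0$, reweighted by $e^{\mathcal H_{0,t}}$ and normalized. We write $\mathbf P$ and $\mathbf E$ for the joint law of the noise and a path $B$ sampled from $\mu_t$.

For $0<n\le1$, let $\kappa(n)=\lim_{t\to\infty}t^{-1}\log\mathbb Ee^{nh_t}$. The limits defining $\gamma$ and $\kappa$ exist by Lemma 3.1. The scales used throughout are

$$\sigma_+(T)=\inf\{\lambda\ge2:T\kappa(1/\lambda)\le1\},\qquad a(T)=\sup_{t\le T}\mathbb E(Y_t)_-,\qquad b(T)=\sup_{t\le T}\mathbb E(h_t)_-,$$

$$\sigma(T)=\max\{\sigma_+(T),\,a(T),\,\log T\},\qquad w(T)=\sqrt{T\sigma(T)}.$$

### 2.2 Scaling limits and the KPZ relation

Define the rescaled field

$$\mathcal L_T(s,x;t,y)=\frac{1}{\sigma(T)}\log Z\big(Ts,w(T)x;\,Tt,w(T)y\big).$$

We equip $\mathscr C(\mathbb R^6_\uparrow)$ with the topology of locally uniform convergence.

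**Theorem 2.1.** *Fix $\Lambda>0$. Every sequence $T_k\to\infty$ has a subsequence along which $\mathcal L_{T_k}$ converges in law in $\mathscr C(\mathbb R^6_\uparrow)$. There is $\chi\in(0,\frac12]$ such that every limit $\mathcal L$ has the following properties.*

*(1°) Almost surely, for all $s<r<t$ and all $x,y$,*
$$\mathcal L(s,x;t,y)=\max_z\,[\mathcal L(s,x;r,z)+\mathcal L(r,z;t,y)].$$

*(2°) The restrictions of $\mathcal L$ to disjoint time intervals are independent. The field $\mathcal Y=\mathcal L+|x-y|^2/2(t-s)$ is invariant in law under time reversal and under all maps $(r,x)\mapsto(r+r_0,\,x+x_0+vr)$.*

*(3°) For each $R$ there is a finite random variable $\Xi$ such that*
$$|\mathcal Y(s,x;t,y)|\le\Xi\,(t-s)^{\chi/2}(1+|x|+|y|)\qquad\text{whenever }|s|,|t|\le R.$$

*(4°) The standard deviation of $\mathcal L(0,0;t,0)$ lies between $c\min\{t^\chi,t^{1/2}\}$ and $C\max\{t^\chi,t^{1/2}\}$. The variables $\mathcal L(0,0;1,0)$ and $\mathcal L(0,x;1,x)$ are asymptotically independent as $|x|\to\infty$.*

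Part (4°) excludes limits that are deterministic, and limits whose fluctuations are constant in space.

**Theorem 2.2.** *Fix $\Lambda>0$. With the same $\chi$, the following hold.*

*(1°) For all $T,K\ge1$, we have $cK^\chi\le\sigma(KT)/\sigma(T)\le CK^{1/2}$.*

*(2°) For all large $T$, we have $\operatorname{Var}h_T\asymp\operatorname{Var}Y_T\asymp\sigma(T)^2$ and $\mathbb Ee^{|h_T|/\sigma(T)}\le C$.*

*(3°) For all large $T$, the polymer of length $T$ satisfies $\mathbf E|B_T|^2\asymp T\sigma(T)$.*

In terms of (1.1), Theorem 2.1 has the following consequence.

**Corollary 2.3.** *Let $f$ be continuous with at most linear growth, and put $\sigma=\sigma(\varepsilon^{-2})$. Let $X_\varepsilon$ solve (1.1) with $X_\varepsilon(x,0)=\exp\{\sigma f(x/\sqrt\sigma)\}$. Along any sequence $\varepsilon\to0$ for which $\mathcal L_{\varepsilon^{-2}}\Rightarrow\mathcal L$,*

$$\frac{\log X_\varepsilon(\sqrt\sigma\,y,t)-\gamma t\varepsilon^{-2}}{\sigma}\ \Longrightarrow\ \max_x\,[f(x)+\mathcal L(0,x;t,y)],$$

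*locally uniformly in $t>0$ and $y\in\mathbb R^2$.*

### 2.3 A formal outline

The following count motivates the proof and is not used in it. Cut a polymer of length $t$ into $t/T$ time slabs. In each slab, it visits one of about $w(t)^2/w(T)^2$ squares of side $w(T)$. Suppose the later noise confines it to a proportion $\epsilon_*$ of these squares. Each slab should then contribute $\sigma(T)^2w(T)^2/(\epsilon_*w(t)^2)$ to the variance of $h_t$. When the contributions are summed, the times cancel because space is two-dimensional, and we get

$$\sigma(t)^3\gtrsim\sigma(T)^3/\epsilon_*.$$

Now suppose $\sigma$ grows slowly over a long range of scales. In that range, good starting points are rare, yet the polymer passes through them regularly. Different scales give independent predictions of its position. Hence $\epsilon_*$ is a power of $T/t$, which contradicts slow growth.

**Organization of the proofs.** Section 3 collects moment bounds. Section 4 shows that slow growth makes good starting points rare. Section 5 gives uniform estimates at *regular* scales, which are those below which $\sigma$ decays like a power. Section 6 makes the count above rigorous and deduces that all scales are regular. Section 7 proves the main theorems.

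## 3 Convexity and moment bounds

### 3.1 Invariance and Gaussian inequalities

White noise is invariant under deterministic, time-dependent spatial translations. Hence $Y$ is invariant in law under the maps in Theorem 2.1 (2°), which we call *shears*. It is also invariant under time reversal. In particular, $Y(s,x;t,y)$ has the law of $Y_{t-s}$.

Call $F$ a *free energy* if $F=\log\int e^{\mathcal H_{s,t}}\,d\nu$ for a deterministic finite measure $\nu\neq0$ on paths. Projecting $\xi$ onto finitely many coordinates approximates $F$ by convex functions of a Gaussian vector, with Lipschitz constant at most $C\sqrt{t-s}$. The following known facts therefore apply.

* **(G1)** By Ehrhard's inequality [14], $F$ has the law of $f(N)$, where $N$ is standard normal and $f$ is convex and nondecreasing. In particular, $f(0)\le\mathbb EF$.
* **(G2)** The function $\psi_F(n)=n^{-1}\log\mathbb Ee^{nF}$, with $\psi_F(0)=\mathbb EF$, is convex on $\mathbb R$ [10]. Gaussian concentration gives $\psi_F(n)\le\mathbb EF+Cn(t-s)$ for $n>0$.
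* **(G3)** Nondecreasing functions of white noise are positively correlated [21]. Since $\varrho\ge0$, free energies are nondecreasing.

We will use (G1) in the following form. If $\mathbb EF\le m$, $u>0$ and $L,\lambda\ge1$, then

$$\mathbb P(F\ge m+u)\ge e^{-L}\quad\Longrightarrow\quad\mathbb P(F\ge m+\lambda u)\ge e^{-C\lambda^2L}. \tag{3.1}$$

Indeed, $f(\sqrt{2L})\ge m+u$ and $f(0)\le m$, so convexity gives $f(\lambda\sqrt{2L})\ge m+\lambda u$.

We also need an elementary averaging fact. If events $\mathcal E_y$ all have probability at least $q$, and $\nu$ is a probability measure, then

$$\mathbb P\big(\nu\{y:\mathcal E_y\text{ occurs}\}\ge q/2\big)\ge q/2. \tag{3.2}$$

**Lemma 3.1.** *(1°) We have $\mathbb EY_t\le\mathbb Eh_t\le0$ and $b\le a$. For $0<n\le1$, we have $\mathbb Ee^{nY_t}\le\mathbb Ee^{nh_t}\le e^{t\kappa(n)}$.*

*(2°) The function $\sigma$ is continuous and nondecreasing, and $\sigma(2T)\le2\sigma(T)$. For $K\ge1$, we have $\sigma_+(KT)\le\sqrt K\sigma_+(T)$. Moreover, $T\kappa(1/\sigma_+(T))\le1$, with equality if $\sigma_+(T)>2$.*

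*(3°) For $t\le T$, we have $\mathbb E(Y_t)_+\le\sigma_+(T)$ and $\mathbb Ee^{|Y_t|/\sigma(T)}+\mathbb Ee^{|h_t|/\sigma(T)}\le C$.*

*(4°) For each $K$, the supremum of $|Y(s,x;t,y)|$ over $|s|,|t|,|x|,|y|\le K$ with $t-s\ge1$ has all exponential moments.*

**Proof.** (1°) Given the noise up to time $t$, the ratio $e^{h_{t+s}-h_t}$ is an average of copies of $e^{h_s}$. By Jensen's inequality, $\mathbb Eh_t$ and $\log\mathbb Ee^{nh_t}$ are superadditive in $t$. Hence the limits defining $\gamma$ and $\kappa$ exist and are suprema. The comparisons with $Y_t$ follow by Jensen's inequality from $e^{h_t}=\int P_t(y)e^{Y(0,0;t,y)}dy$.

(2°) By (G2), $\kappa(n)/n$ is convex and $0\le\kappa(n)\le Cn^2$. Thus $\kappa(n)/n^2$ is nondecreasing, and $\kappa$ is continuous on $(0,1)$. This gives the claims about $\sigma_+$.

Next, $e^{Y_{t+s}}$ is an average over $z$ of $e^{Y(0,0;t,z)+Y(t,z;t+s,0)}$. Hence $a$ is subadditive. Also $a(0+)=0$, so $a$ is continuous.

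(3°) The first bound follows from $x_+\le e^{x-1}$. Take $F=Y_t$ and $n=1/\sigma(T)$. Then $\psi_F(n)\le\sigma(T)$ and $\psi_F(0)\ge-\sigma(T)$, so (G2) gives $\psi_F(-n)\ge-3\sigma(T)$. Finally, $\mathbb Ee^{-nh_t}\le\mathbb Ee^{-nY_t}$ by Jensen's inequality.

(4°) Write the bridge as a straight line plus $\sqrt{t-s}\,\beta(\frac{r-s}{t-s})$, where $\beta$ is a standard bridge with $\frac13$-Hölder norm $\|\beta\|$. For fixed $\beta$, the energy is a Gaussian field in $(s,x,t,y)$ with bounded mean and variance. Its canonical distance is at most $C'(1+\|\beta\|)$ times the cube root of the Euclidean distance.

Let $G_\beta$ be the supremum of its absolute value. Dudley's bound and Gaussian concentration give $\mathbb Ee^{\lambda G_\beta}\le\exp\{C'_\lambda(1+\|\beta\|)\}$, which is integrable in $\beta$. Since $e^{|Y|}\le C'E^\beta e^{G_\beta}$ by Jensen's inequality, the claim follows. ■

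The next lemma bounds the displacement of the polymer. It applies both to $\mu_t$ and to the polymer built from the bridge from $(0,0)$ to $(t,0)$. Denote either measure by $\mu$, and let $F$ be $h_t$ or $Y_t$ accordingly.

**Lemma 3.2.** *For $0\le s<s'\le t$, $R>0$ and $0<n\le1$,*

$$\mathbb E\big[e^{nF}\mu(|B_{s'}-B_s|\ge R)^n\big]\le4e^{-nR^2/4(s'-s)}\,\mathbb Ee^{nF}. \tag{3.3}$$

*Moreover, for $K>0$,*

$$\mathbb E\,\mu\Big(\sup_{r\le t}|B_r|\ge Kw(t)\Big)\le Ce^{-cK^2}. \tag{3.4}$$

**Proof.** By the Cameron–Martin theorem, weighting the path by $e^{v\cdot(B_{s'}-B_s)}$ shifts it deterministically and multiplies the total mass by at most $e^{|v|^2(s'-s)/2}$. The shift does not change the law of $F$. Apply this in the four coordinate directions with $|v|=R/(\sqrt2(s'-s))$ to obtain (3.3).

For (3.4), take $n=1/\sigma(t)$, a dyadic interval of length $2^{-k}t$, and $R_k=K\sqrt{(k+1)2^{-k}}\,w(t)$. We use $\mu(\cdot)\le\mu(\cdot)^{n/2}$, the Cauchy–Schwarz inequality, (3.3) and Lemma 3.1 (3°). They show that the increment over this interval exceeds $R_k$ with averaged probability at most $Ce^{-K^2(k+1)/8}$. Sum over all dyadic intervals, and note that $\sum_kR_k\le CKw(t)$. ■

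### 3.2 Partition functions between squares

The following bounds let us move an endpoint by $w(S)$ at a cost of order $\sigma(S)$.

**Lemma 3.3.** *Let $g\ge0$ be deterministic, $S\ge1$ and $K\ge1$. Then*

$$\mathbb E\sup_{|y|\le Kw(S)}\int Z(0,y;1,u)g(u)\,du\le e^{CK^2\sigma(S)}\int P_{S+1}(u)g(u)\,du. \tag{3.5}$$

*Also, for a random variable $\zeta$ with $\mathbb E\zeta_-\le\sigma(S)$,*

$$\log\int Z(0,0;S,u)g(u)\,du\ge\log\int P_S(u)g(u)\,du+\zeta. \tag{3.6}$$

**Proof.** We have $P_1(u-y)\le(S+1)e^{|y|^2/2S}P_{S+1}(u)$. Cover the disc by $CK^2S\sigma(S)$ unit squares. On each of them, $\mathbb E\sup_ye^{Y(0,y;1,u)}\le C$ by a shear and Lemma 3.1 (4°). Since $S\le e^{\sigma(S)}$, this proves (3.5).

For (3.6), apply Jensen's inequality with the probability density proportional to $P_Sg$. Then $\zeta$ is the corresponding average of $Y(0,0;S,\cdot)$. ■

The *squares at scale $S$* are $Q_i=z_i+[0,w(S))^2$, where $z_i=w(S)i$ and $i\in\mathbb Z^2$. We write $i(x)$ for the index of the square containing $x$, and we put

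$$M_t(i,j)=\log\sup_{x\in Q_i}\int_{Q_j}Z(0,x;t,y)\,dy.$$

**Proposition 3.4.** *Let $S\ge3$ and $0<n\le1$. For $t\ge S$,*

$$\mathbb Ee^{nM_t(0,j)}\le\exp\Big\{Cn\sigma(S)-\frac{n|z_j|^2}{2(t+2S)}\Big\}\,\mathbb Ee^{nY_{t+2S}}. \tag{3.7}$$

*For $t\ge3S$,*

$$e^{(t-2S)\kappa(n)}\le Ce^{Cn\sigma(S)}\Big(1+\frac{t}{nS\sigma(S)}\Big)\,\mathbb Ee^{nY_t}. \tag{3.8}$$

*For $T\ge S$,*

$$a(T)\le C\sigma(S)+C\sigma_+(T)\log(eT/S),\qquad\sigma(T)\le C(T/S)^{2/3}\sigma(S). \tag{3.9}$$

**Proof.** Let $V=\iint P_{S+1}(u)Z(1,u;t,y)P_S(z_j-y)\,du\,dy$, and note that $\mathbb 1_{Q_j}\le e^{C\sigma(S)}P_S(z_j-\cdot)$. Condition on the noise in $[1,t]$. Then (3.5) and Jensen's inequality give
$$\mathbb Ee^{nM_t(0,j)}\le e^{Cn\sigma(S)}\mathbb EV^n.$$
Applying (3.6) at both ends gives
$$\mathbb EV^n\le e^{Cn\sigma(S)}\,\mathbb EZ(-S,0;t+S,z_j)^n.$$
This proves (3.7).

Next, decompose $e^{h_{Nt}}$ according to the squares visited at multiples of $t$. Since $x\mapsto x^n$ is subadditive,
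$$\mathbb Ee^{nh_{Nt}}\le\Big(\sum_j\mathbb Ee^{nM_t(0,j)}\Big)^N.$$
Let $N\to\infty$, sum (3.7) over $j$, and replace $t$ by $t-2S$. This gives (3.8).

For (3.9), times $t\le3S$ are covered by the subadditivity of $a$. For $3S\le t\le T$, take $F=Y_t$ and $n=1/(2\sigma_+(T))$. Since $\sigma_+(T)\le\sqrt{T/S}\,\sigma(S)$, (3.8) gives
$$\psi_F(n)\ge-C\sigma(S)-C\sigma_+(T)\log(eT/S).$$
By (G2), $\mathbb EY_t\ge2\psi_F(n)-\psi_F(2n)$, and we know $\psi_F(2n)\le\sigma_+(T)$. Together with $\mathbb E(Y_t)_+\le\sigma_+(T)$, this proves the first bound in (3.9). The second follows from the first. ■

### 3.3 The polymer at a typical time

The polymer chooses its squares according to the noise. The next lemma shows that this choice biases local quantities by only a bounded amount.

**Lemma 3.5.** *Let $3\le S\le t/8$, and use squares at scale $S$. Let $B$ be the polymer of length $t$, and include in $\mathbf P$ an independent time $s$ that is uniform on $I=[t/4,t/2]$.*

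*(1°) We have $\mathbf E|B_{s+S}-B_s|^2\le Cw(S)^2$.*

*(2°) Let $W(s,i)\ge0$ be determined by the noise in $[s,s+S]$, with $\mathbb Ee^{W(s,i)}\le C_W$ for all $(s,i)$. Then $\mathbf EW(s,i(B_s))\le C\log(eC_W)$.*

*(3°) Let $\mathcal E_s$ be a set of paths on $[s,s+S]$, determined by the noise in that interval. Suppose that its total $Z$-weight from every starting point is at most $e^{-2\lambda}$, where $\lambda>0$. Then $\mathbf P(B\in\mathcal E_s)\le C\sigma(S)/\lambda$.*

**Proof.** For $\theta\in[0,S)$, cut $[0,t]$ at the times $S+\theta,\,2S+\theta,\dots$, so that the first and last pieces have lengths in $[S,2S)$. There are at most $t/S$ pieces. Let $s_k$ be the cutting times, $i_k=i(B_{s_k})$, and $n=1/(2\sigma(4S))$. For a small constant $c_0$, set

$$U=\sum_{k:\,s_k\in I}\Big(\lambda\mathbb 1_{\mathcal E_{s_k}}+\frac{c_0|i_{k+1}-i_k|^2}{n}+\frac{W(s_k,i_k)}{2n}\Big).$$

On a given piece, let $M$ be the variable of Section 3.2. Let $M'$ be the same variable with the weight of $\mathcal E_{s_k}$ multiplied by $e^\lambda$. Then
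$$e^{M'}\le e^M+e^\lambda\min\{e^M,e^{-2\lambda}\}\le e^M+e^{M/2}.$$
By (3.7), $\mathbb Ee^{2nM'(i,j)}\le Ce^{-c|i-j|^2}$. The Cauchy–Schwarz inequality then gives

$$\sum_j\mathbb E\exp\{nM'(i,j)+c_0|i-j|^2+W(s_k,i)/2\}\le C\sqrt{C_W}.$$

By Jensen's inequality, $\int U\,d\mu_t\le\log\int e^U\,d\mu_t$. Decompose the last integral according to the sequence $(i_k)$, raise it to the power $n$, and use the independence of the pieces. We obtain

$$\mathbf EU\le-\mathbb Eh_t+\frac{t}{nS}\log(C\sqrt{C_W}).$$

Since $-\mathbb Eh_t\le\sigma(t)\le2(t/S)\sigma(S)$, we have $n\mathbf EU\le C(t/S)\log(eC_W)$. Integrating over $\theta$ proves (2°). Taking $W=0$ proves (1°) and (3°). ■

## 4 Upper deviations and the rarity of good starting points

### 4.1 Repetition in time

An upper deviation that is not too unlikely will eventually be met by a longer polymer. This limits its size.

**Lemma 4.1.** *If $\mathbb P(h_t\ge u)\ge q$, then $u\le42\,b(3t/q)+\log(2/q)$.*

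**Proof.** Let $K=\lceil2/q\rceil$ and $b=b(3t/q)$. Apply (3.2) with the endpoint distribution at time $(k-1)t$. Given the noise up to that time, the event
$$h_{kt}-h_{(k-1)t}\ge u+\log(q/2)$$
has probability at least $q/2$. Thin these events with independent randomness, so that each has conditional probability exactly $q/2$. Let $k^*$ be the first index at which one occurs.

Then $\mathbb P(k^*\le K)\ge1-e^{-1}$, and Markov's inequality gives

$$\mathbb P\big(k^*\le K,\ h_{(k^*-1)t}<-20b\big)\le\frac{Kq}{2}\cdot\frac1{20}\le\frac3{40}.$$

On $\{k^*\le K\}$, Jensen's inequality shows that the negative part of $h_{Kt}-h_{k^*t}$ has conditional mean at most $b$. So this increment is below $-20b$ with probability at most $1/20$.

Consequently, $h_{Kt}\ge u+\log(q/2)-40b$ with probability greater than $1/2$. On the other hand, $\mathbb E(h_{Kt})_+\le\mathbb E(h_{Kt})_-\le b$, so $\mathbb P(h_{Kt}>2b)\le1/2$. The claim follows. ■

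The next bound absorbs the logarithmic errors caused by positive temperature. It is the first of two places where the dimension matters.

**Lemma 4.2.** *For all $T\ge3$, we have $b(T)\ge c\log T$.*

**Proof.** Since $b(3)>0$, we may take $T$ large.

*Case 1: $\kappa(1/2)=2c_*>0$.* Put $C_*=c_*+2|\gamma|$ and $t=(\log T)/C_*$, so that $\mathbb Ee^{h_t/2}\ge e^{c_*t}$. Suppose that $\mathbb P(h_t\ge u)<e^{-u/2}$ for all $u\in[c_*t,C_*t]$. Since $\mathbb Ee^{h_t}=e^{|\gamma|t}$, we would get
$$\mathbb Ee^{h_t/2}\le e^{c_*t/2}+C_*t+1,$$
which is false for large $t$. So $\mathbb P(h_t\ge u)\ge e^{-u/2}$ for some $u$ in this interval. Lemma 4.1 gives $u/2\le42b(T)+\log2$, as required.

*Case 2: $\kappa(1/2)=0$.* Let $F=h_T$. For $n\in[\frac14,\frac12]$, let $\mathbb E_n$ denote expectation under the density proportional to $e^{nF}$. Define

$$U=\int_1^T\!\!\int_{|x|\le R\sqrt s}s^{-1}\,\xi(dx,ds),\qquad\mathbb EU^2=\pi R^2\log T.$$

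For a large constant $R$, (3.3) gives $\mathbb E_n\mu_T(|B_s|\le R\sqrt s/2)\ge1/2$. Gaussian integration by parts then yields

$$\mathbb E_nU\ge n\Lambda^{1/2}\int_1^Ts^{-1}\,\mathbb E_n\mu_T(|B_s|\le R\sqrt s/2)\,ds\ge c\log T.$$

The relative entropy of the tilted law is $n^2\psi_F'(n)$. By the entropy inequality, it is at least $(\mathbb E_nU)^2/(2\mathbb EU^2)\ge c\log T$. Since $\psi_F(1/2)\le0$, we conclude that $\mathbb Eh_T\le\psi_F(1/4)\le-c\log T$. ■

### 4.2 Comparison of the scales $\sigma$ and $b$

We first convert exponential moments into lower bounds on probabilities.

**Lemma 4.3.** *There is a constant $C_2$ with the following property. If $t\ge12$, $0<n<n'\le1$ and $t\kappa(n)\ge C_2(1+n\sigma(t))$, then*

$$\mathbb P(Y_t\ge1/n)\ge\exp\Big\{-\frac{n}{n'-n}\,t\kappa(n')\Big\}.$$

**Proof.** Take $S=t/4$. For $C_2>4$ we have $S\kappa(n)>1$, so $\sigma(S)\ge1/n$. By (3.8), $\mathbb Ee^{nY_t}\ge e+1$ when $C_2$ is large. Hölder's inequality now gives

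$$1\le\mathbb E[e^{nY_t};Y_t\ge1/n]\le e^{t\kappa(n')n/n'}\,\mathbb P(Y_t\ge1/n)^{1-n/n'}.\qquad■$$

The following proposition says that $b$ catches up with $\sigma$ after a controlled delay.

**Proposition 4.4.** *There are constants $A\ge20$, $C_1$ and $c_1\in(0,1)$ with the following property. If $3\le T_0<T_1$, $\sigma(T_1)=A\sigma(T_0)$ and $L=\log(T_1/T_0)$, then*

$$b(T_1e^{C_1L})\ge c_1\sigma(T_1).$$

**Proof.** Write $\sigma_i=\sigma(T_i)$, and note that $L\ge1$. Let $\delta$ be a small constant. By Lemma 4.2, we may assume that $b(T_1)\le\delta\sigma_1$ and $\log T_1\le\delta\sigma_1$. We claim that, for some $t\le CT_1$,

$$\mathbb P(Y_t\ge\sigma_1/20)\ge e^{-CL}. \tag{4.1}$$

This claim is enough. By (3.2), it gives $\mathbb P(h_t\ge\sigma_1/20-CL)\ge e^{-CL}$. Lemma 4.1 then gives $\sigma_1\le Cb(T_1e^{CL})+CL$, and $L\le Cb(T_1)$ by Lemma 4.2.

**Step 1.** We prove (4.1) when $\sigma_+(T_1)\ge\sigma_1/10$. Let $n_1=1/\sigma_+(T_1)$. Then $T_1\kappa(n_1)=1$ and $T_0\kappa(2n_1)\le1$, so $\kappa(2n_1)\le e^L\kappa(n_1)$.

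Divide $[n_1,2n_1]$ into $\lceil L\rceil$ intervals in geometric progression. One of them, say $[n,n']$, satisfies $\kappa(n')\le e\kappa(n)$ and $n/(n'-n)\le CL$. Put $t=M/\kappa(n)\in[MT_0,MT_1]$. By (3.9), $n\sigma(t)\le CM^{2/3}$. For a large constant $M$, Lemma 4.3 applies and gives (4.1).

**Step 2.** Now suppose that $\sigma_+(T_1)<\sigma_1/10$, so that $\sigma_1=a(T_1)$. By Lemma 3.1 (3°), there is $t\le T_1$ with $\mathbb EY_t\le-0.8\sigma_1$. Since $a(2T_0)\le2\sigma_0$, we have $t>2T_0$. Put $t'=t-T_0$.

By Markov's inequality and (3.4), with probability at least $1/2$ we have both
$$h_{t'}\ge-4\delta\sigma_1\qquad\text{and}\qquad\mu_{t'}(|B_{t'}|\le Cw(T_1))\ge1/2.$$
This disc is covered by at most $e^{CL}$ squares at scale $T_0$. Hence, for some $j$,

$$\mathbb P\Big(\log\int_{Q_j}Z(0,0;t',y)\,dy\ge-4\delta\sigma_1-CL\Big)\ge e^{-CL}.$$

Use the time reversal of (3.6) to continue these paths to $(t,z_j)$. With conditional probability at least $1/2$, this costs at most $C\sigma_0$. Since $P_t\le1$, we get

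$$\mathbb P(Y_t\ge-4\delta\sigma_1-CL-C\sigma_0)\ge e^{-CL}.$$

The constants here do not depend on $\delta$ or $A$, and $L\le\delta\sigma_1$. For small $\delta$ and large $A$, the level is therefore at least $-\sigma_1/2$. Now (3.1), with $m=-0.8\sigma_1$ and $\lambda=6$, gives (4.1). ■

### 4.3 Rarity

**Lemma 4.5.** *For each $\delta\in(0,1)$ there is $L_\delta$ with the following property. If $L_\delta\le L\le\log T$, $t\le Te^{-L/2}$ and $\mathbb E(h_t)_-\ge2\delta\sigma(T)$, then*

$$\mathbb P(h_t\ge-\delta\sigma(T))\le e^{-c\delta^2L}.$$

**Proof.** Write $\sigma=\sigma(T)$, and represent $h_t$ as $f(N)$ by (G1). Lemma 4.1 with $q=3e^{-L/2}$ gives $\mathbb P(h_t\ge44\sigma)<q$. Hence $f(\sqrt L/2)\le44\sigma$ for large $L$. Also $-2\sigma\le f(0)\le0$.

By convexity, $f$ lies below the line $y\mapsto f(0)+92\sigma y/\sqrt L$ on $[0,\sqrt L/2]$, and above it on $(-\infty,0]$. The second fact gives
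$$2\delta\sigma\le\mathbb E(h_t)_-\le-f(0)+92\sigma/\sqrt L.$$
Thus $f(0)\le-\frac74\delta\sigma$ for large $L$. The first fact then gives $f(\delta\sqrt L/200)<-\delta\sigma$, and the Gaussian tail bound completes the proof. ■

## 5 Uniform estimates at regular scales

Given $\chi>0$ and $C_0\ge1$, call $T\ge8$ **$(\chi,C_0)$-regular** if

$$\sigma(t)\le C_0(t/T)^\chi\sigma(T)\qquad\text{for all }1\le t\le T.$$

The scale $T=8$ is $(1,8)$-regular. In this section, primed constants depend also on $(\chi,C_0,K)$.

**Proposition 5.1.** *Let $T$ be $(\chi,C_0)$-regular and $K\ge1$. Write $\sigma=\sigma(T)$ and $w=w(T)$.*

*(1°) Let $\Xi$ be the supremum of $|Y|+|\log Z|$ over $|s|,|t|\le KT$, $t-s\ge T$ and $|x|,|y|\le Kw$. Then $\mathbb Ee^{c'\Xi/\sigma}\le C'$.*

*(2°) If $T\ge C'$, then $\sigma_+(T)\ge c'\sigma$ and $\mathbb P(Y_T\ge c'\sigma)\ge c'$.*

*(3°) Define $Z^R$ like $Z$, but using only paths that stay within distance $Rw$ of the origin. If $T=8$ or $T\ge C'$, then for some $R\le C'$,*

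$$\mathbb P\Big(\int_{[0,1]^2}\int_{[0,1]^2}Z^R(0,x;T,y)\,dx\,dy\ge e^{K\sigma}\Big)\ge c'.$$

**Proof of (1°).** On the given set, $|Y-\log Z|\le C'\sigma$. So it suffices to bound $\log Z$ from both sides.

**Step 1 (lower bound).** Choose $k_T$ with $T/16<2^{k_T}\le T/8$. For $0\le k\le k_T$, choose a point $(r_k,x_k)\in2^k\mathbb Z\times w(2^k)\mathbb Z^2$ such that
$$2^{k+1}\le r_k-s<3\cdot2^k\qquad\text{and}\qquad|x_k-x|\le w(2^k).$$
Construct a similar chain backward from $(t,y)$, and join the two top points. Restrict the path to the unit square at each point of the chain. By Jensen's inequality, $\log Z(s,x;t,y)$ is at least the sum over all links of the average of $\log Z$ over these unit squares.

A link at level $k$ has duration comparable to $2^k$, and its heat kernel costs at most $C'\sigma(2^k)$. By Lemma 3.1 (3°), its average of $Y$ has an exponential tail on the scale $C'\sigma(2^k)$. There are at most $C'(T/2^k)^3$ possible links at this level.

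Therefore, outside an event of probability $C'e^{-u}$, every link at every level $k$ contributes at least
$$-C'\sigma(2^k)(1+u+k_T-k).$$
By regularity, the sum over $k$ is at least $-C'\sigma(1+u)$.

The two end links have duration at most $3$. By Lemma 3.1 (4°) and a union bound over $C'T^3$ unit cubes, they contribute at least $-C'(\log T+u)$ outside an event of the same probability.

**Step 2 (upper bound).** For $|x'-x|\le1$ and any $z$,

$$\log\frac{Z(s,x;s+1,z)}{Z(s-1,x';s+1,z)}\le C-\frac{|z-x|^2}{8}+|Y(s,x;s+1,z)|+|Y(s-1,x';s+1,z)|.$$

Let $(s,x)$ range over a unit cube. The arguments with $|z-x|\le m$ are covered by $Cm^C$ sheared copies of a set as in Lemma 3.1 (4°). Hence the supremum of the right-hand side over $(s,x,x',z)$ has a finite exponential moment.

Take the maximum over $C'T^3$ unit cubes, and argue in the same way at the other end. Outside an event of probability $C'e^{-u}$, we get

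$$Z(s,x;t,y)\le e^{C'(\log T+u)}\,Z(s-1,x';t+1,y')$$

for all points in the given set and all $|x'-x|,|y'-y|\le1$.

Multiply by $Z(-(K+2)T,0;s-1,x')\,Z(t+1,y';(K+2)T,0)$ and integrate over $x'$ and $y'$. Step 1, applied with $K+2$, bounds these two factors from below. The resulting integral on the right is at most $Z(-(K+2)T,0;(K+2)T,0)$, which Lemma 3.1 (3°) controls. This proves the upper bound. ■

**Proof of (2°).** For large $T$,
$$\log T\le2\sigma(\sqrt T)\le2C_0T^{-\chi/2}\sigma<\sigma.$$
So $\sigma$ equals $\sigma_+(T)$ or $a(T)$. In the second case, (3.9) with $S=\delta T$ gives
$$\sigma\le CC_0\delta^\chi\sigma+C\sigma_+(T)\log(e/\delta).$$
Choosing $\delta$ small shows that $\sigma_+(T)\ge c'\sigma$.

Next, let $n=1/\sigma_+(T/M)$, so that $1/n\ge c'\sigma/\sqrt M$. For large $T$, we have $T\kappa(n)=M$ and $n\sigma\le C'\sqrt M$. Fix $M$ so large that Lemma 4.3 applies with $t=T$ and $n'=2n$.

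By regularity, $\sigma(\delta'T)\le1/(2n)$ for a constant $\delta'>0$. Hence $T\kappa(2n)\le1/\delta'$, and Lemma 4.3 gives $\mathbb P(Y_T\ge c'\sigma)\ge c'$. ■

**Proof of (3°).** For $T=8$, the logarithm of the integral of $Z$ is a nonconstant free energy. It is unbounded above by (G1), and $Z^R$ increases to $Z$ as $R\to\infty$.

For large $T$, part (2°) and (3.1) give $\mathbb P(Y_T\ge(K+4)\sigma)\ge2q$ for a constant $q>0$. By (3.4) and a shear, we can choose $R$ so that
$$\mathbb P\big(Z^R(0,x;T,y)<Z(0,x;T,y)/2\big)\le q\qquad\text{for all }x,y\in[0,1]^2.$$
On these squares, $P_T(y-x)\ge e^{-\sigma}/8$. By (3.2), the integral is at least $(q/32)e^{(K+3)\sigma}$ with probability at least $q/2$. For large $T$, this exceeds $e^{K\sigma}$. ■

## 6 Regularity of all scales

### 6.1 Prediction of the polymer and a variance bound

The next proposition is the rigorous form of the count in Section 2.3. Only its additive constant depends on the regularity parameters. This is what allows it to be iterated.

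**Proposition 6.1.** *For every $\delta\in(0,1)$, there are $\vartheta\in(0,\frac14]$ and $c_\delta>0$, depending only on $(\delta,\Lambda,\varrho)$, with the following property. Let $T$ be $(\chi,C_0)$-regular, with $T=8$ or $T\ge C'$. Put $t_0=3T$. Suppose that $t_j>0$ and $\ell_j\ge0$, for $1\le j\le J$, satisfy*

$$\sigma(t_{j-1})\le\vartheta\sigma(t_j),\qquad\ell_j\le\sigma(t_j),\qquad\mathbb P\big(h_{t_j}\ge-\delta\sigma(t_j)\big)\le e^{-\ell_j}.$$

*Then*

$$c_\delta\sum_{j=1}^J\ell_j\le J\log4+3\log\frac{\sigma(t_J)}{\sigma(T)}+C'.$$

*Here $C'$ may depend on $(\delta,\chi,C_0)$.*

**Proof.** Write $\sigma_j=\sigma(t_j)$, $\tau_j=t_j-t_{j-1}$ and $\Sigma=\sum_j\ell_j$. Note that $t_j\ge2t_{j-1}$. Let $m$ be an integer to be chosen in Step 1. Consider the polymer of length $t=16mt_J$, with $s$ uniform on $I$ as in Lemma 3.5. From Step 2 on, $Q_i$ denotes a square at scale $3T$.

Call a point $(r,x)$ *$j$-good* if

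$$\log\int Z(r,x;r+\tau_j,y)\,dy\ge-\delta\sigma_j/2.$$

**Step 1 (the polymer visits good points).** Let $\mathcal E_s$ be the set of paths for which none of the points $(s+l\tau_j,B_{s+l\tau_j})$, $0\le l<m$, is $j$-good. Its total weight from any starting point is at most $e^{-m\delta\sigma_j/2}$. By Lemma 3.5 (3°) and (3.9),

$$\mathbf P(\mathcal E_s)\le\frac{C\sigma(mt_j)}{m\delta\sigma_j}\le\frac{C}{\delta m^{1/3}}.$$

Choose $m=m(\delta)$ so that this is at most $1/4$.

Let $q_j(r)$ be the probability that $(r,B_r)$ is $j$-good. For each fixed $s$, the sum $\sum_{l<m}q_j(s+l\tau_j)$ is at least the probability that $\mathcal E_s$ fails. Integrate over $s\in[t/4+t_{j-1},\,t/2-mt_j]$, an interval of length at least $t/8$. This gives
$$m\int_Iq_j(s+t_{j-1})\,ds\ge t/16.$$
With $p=1/(16m)$, we obtain

$$\mathbf P\big((s+t_{j-1},B_{s+t_{j-1}})\text{ is }j\text{-good}\big)\ge4p.$$

**Step 2 (prediction from the later noise).** Let $\mathcal G_j(s,i)$ be the event that $(s+t_{j-1},y)$ is $j$-good for some $y$ with $|y-z_i|\le K_1w(t_{j-1})$. By Step 1 and Lemma 3.5 (1°), we can choose $K_1=K_1(\delta)$ so that

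$$\mathbf P\big(\mathcal G_j(s,i(B_s))\big)\ge3p. \tag{6.1}$$

For fixed $(s,i)$, however, this event is rare. By translation, take $s=0$ and $i=0$. Put $S=t_{j-1}$ and
$$V=\iint P_{S+1}(u)Z(S+1,u;t_j,y)\,du\,dy.$$
By (3.5) and Markov's inequality,
$$\mathbb P(\mathcal G_j)\le e^{-\delta\sigma_j/4}+\mathbb P\big(\log V\ge-\tfrac34\delta\sigma_j-CK_1^2\sigma_{j-1}\big).$$
By (3.6), given $V$, we have $h_{t_j}\ge\log V-4\sigma_{j-1}$ with probability at least $1/2$. Choose $\vartheta$ so that $(CK_1^2+4)\vartheta\le\delta/4$. Then

$$\mathbb P(\mathcal G_j(s,i))\le e^{-\delta\sigma_j/4}+2e^{-\ell_j}\le3e^{-\delta\ell_j/4}. \tag{6.2}$$

Let $\Gamma(s,i)=\sum_j\ell_j\mathbb 1_{\mathcal G_j(s,i)}$. Since $\Gamma\le\Sigma$, (6.1) gives
$$\mathbf P\big(\Gamma(s,i(B_s))\ge p\Sigma\big)\ge2p.$$
For fixed $(s,i)$, the events $\mathcal G_j(s,i)$ depend on the disjoint intervals $(s+t_{j-1},s+t_j)$. By (6.2), $\mathbb Ee^{\delta\Gamma/4}\le4^J$, and therefore

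$$\mathbb P(\Gamma(s,i)\ge p\Sigma)\le\epsilon_*:=4^Je^{-\delta p\Sigma/4}. \tag{6.3}$$

Define
$$\eta(s,i)=\mathbb 1\{\Gamma(s,i)\ge p\Sigma,\ |z_i|\le K_2w(t)\}.$$
This variable is determined by the noise after time $s+3T$. By (3.4), we can choose $K_2$ so that $\mathbf P(\eta(s,i(B_s))=1)\ge5p/3$.

**Step 3 (the base scale).** Write $\sigma=\sigma(T)$. Let $Q_i^*\supset Q_i$ be the disc of radius $K_3w(3T)$ about $z_i$. By Lemma 3.5 (1°), we can choose $K_3$ so that $B_{s+3T}\in Q^*_{i(B_s)}$ with probability at least $1-p/3$.

Let $W(s,i)$ be the supremum of $\sigma^{-1}|\log Z(r,x;r',y)|$ over $x,y\in Q_i^*$ and over the three time pairs
$$(r,r')=(s,s+T),\qquad(s+2T,s+3T),\qquad(s,s+3T).$$
By Proposition 5.1 (1°) and Lemma 3.5 (2°), there is $K_4\le C'$ such that $W(s,i(B_s))\le K_4$ with probability at least $1-p/3$.

Define
$$\mathcal D(s,i)=\{\eta(s,i)=1,\ B_s\in Q_i,\ B_{s+3T}\in Q_i^*,\ W(s,i)\le K_4\}.$$
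These events have total probability at least $p$. Averaging over an offset $\theta$, we find a set $I_\theta=I\cap(\theta+3T\mathbb Z)$ such that

$$\sum_{s\in I_\theta}\sum_i\mathbf P(\mathcal D(s,i))\ge\frac{pt}{12T}, \tag{6.4}$$

where $s$ is now deterministic in each term.

Let $\mathcal A(s,i)$ be the event of Proposition 5.1 (3°) with $K=3K_4+1$, translated to the time interval $[s+T,s+2T]$ and the point $z_i$. It is increasing, and its probability $q\ge c'$ does not depend on $(s,i)$. Since its paths are confined, $\mathcal A(s,i)$ and $\mathcal A(s,i')$ are independent when $|i-i'|\ge C'$.

**Step 4 (a covariance bound).** We claim that

$$\mathbb E\big[h_t\,\eta(s,i)(\mathbb 1_{\mathcal A(s,i)}-q)\big]\ge q\sigma\,\mathbf P(\mathcal D(s,i)). \tag{6.5}$$

Condition on the noise outside $[s+T,s+2T]$. This determines $\eta(s,i)$ and the first two suprema in the definition of $W(s,i)$. If one of these suprema exceeds $K_4$, then $\mathcal D(s,i)$ fails, and the conditional covariance is nonnegative by (G3).

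Otherwise, define $\tilde h$ like $h_t$, but with the kernel $Z(s,x;s+3T,y)$ replaced by

$$\max\big\{Z(s,x;s+3T,y),\ e^{(K_4+1)\sigma}\,\mathbb 1_{Q_i}(x)\,\mathbb 1_{Q_i^*}(y)\big\}.$$

Then $\tilde h$ is nondecreasing in the noise. On $\mathcal A(s,i)$, the Chapman–Kolmogorov equation gives
$$Z(s,x;s+3T,y)\ge e^{-2K_4\sigma}e^{(3K_4+1)\sigma}\qquad\text{for }x,y\in Q_i^*.$$
Hence $\tilde h=h_t$ on $\mathcal A(s,i)$. Moreover, Jensen's inequality gives

$$\tilde h\ge h_t+\sigma\,\mu_t(B_s\in Q_i,\ B_{s+3T}\in Q_i^*)\,\mathbb 1\{W(s,i)\le K_4\}.$$

Under the conditioning, (G3) yields $\mathbb E[h_t\mathbb 1_{\mathcal A}]=\mathbb E[\tilde h\mathbb 1_{\mathcal A}]\ge q\,\mathbb E\tilde h$. Combined with the last display, this proves (6.5).

**Step 5 (conclusion).** Let
$$U=\sum_{s\in I_\theta}\sum_i\eta(s,i)(\mathbb 1_{\mathcal A(s,i)}-q).$$
The inner sums are martingale differences when time is run backward. Using the finite range of dependence in $i$, together with (6.3), we get

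$$\mathbb EU^2\le C'\,\frac tT\cdot\frac{w(t)^2}{w(T)^2}\,\epsilon_*=C'\Big(\frac tT\Big)^2\frac{\sigma(t)}{\sigma}\,\epsilon_*.$$

This count of squares is the second use of the dimension.

By (6.4) and (6.5), $\operatorname{Cov}(h_t,U)\ge c'\sigma t/T$. By Lemma 3.1 (3°), $\operatorname{Var}h_t\le C\sigma(t)^2$. The Cauchy–Schwarz inequality therefore gives
$$1/\epsilon_*\le C'(\sigma(t)/\sigma)^3.$$
Since $\sigma(t)\le32m\sigma(t_J)$, the proposition holds with $c_\delta=\delta p/4$. ■

### 6.2 Iteration over scales

**Proposition 6.2.** *There are $\chi>0$ and $C_0$ such that every $T\ge8$ is $(\chi,C_0)$-regular.*

**Proof.** Let $A$, $C_1$ and $c_1$ be as in Proposition 4.4. Fix an integer $k$ with $(1+1/C_1)^k\ge1+4k$, and put $\delta=c_1A^{-k}/4$. Let $\vartheta$ be given by Proposition 6.1, and fix an integer $k'\ge k$ with $A^{-k'}\le2\delta\vartheta$. All of these depend only on $(\Lambda,\varrho)$.

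Let $T$ be any scale to which Proposition 6.1 applies. Put $T_0=T$. For $j\ge1$, let $T_j$ be the first time at which $\sigma$ reaches $A^j\sigma(T)$. Write $L_j=\log(T_{j+1}/T_j)$.

**Step 1 (admissible indices).** Call $J\ge k'$ *admissible* if, for some $j$ with $J-k\le j<J$,

$$C_1L_j\le\sum_{j<i<J}L_i+L_J/2.$$

Suppose $J$ is not admissible. Then the numbers $L_J/2+\sum_{J-l\le i<J}L_i$ grow by a factor of at least $1+1/C_1$ each time $l$ increases by one, up to $l=k$. By the choice of $k$,
$$L_J\le\frac1{2k}\sum_{J-k\le i<J}L_i.$$
Consequently, the inadmissible indices in $[k',N)$ carry at most half of $\sum_{i<N}L_i$.

**Step 2 (long admissible indices give rare events).** Let $J$ be admissible, with $L_J\ge L_\delta$. Proposition 4.4, applied to the pair $(T_j,T_{j+1})$, gives
$$b(T_{J+1}e^{-L_J/2})\ge4\delta\sigma(T_{J+1}).$$
So there is $t_J\le T_{J+1}e^{-L_J/2}$ with $\mathbb E(h_{t_J})_-\ge2\delta\sigma(T_{J+1})$. In particular,
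$$2\delta\sigma(T_{J+1})\le\sigma(t_J)\le\sigma(T_{J+1}).$$
By Lemma 4.5,
$$\mathbb P\big(h_{t_J}\ge-\delta\sigma(t_J)\big)\le e^{-\ell_J},\qquad\text{where }\ell_J=c\delta^2L_J\le\sigma(t_J).$$

Split these indices into residue classes modulo $k'$. Within each class, the times $t_J$ satisfy the hypotheses of Proposition 6.1, by the choice of $k'$. Hence the sum of $L_J$ over all such $J<N$ is at most $CN+C'$.

The remaining admissible indices contribute at most $L_\delta N$. Together with Step 1, this gives

$$\log\frac{T_N}{T}\le2\log\frac{T_{k'}}{T}+C_*N+C'\qquad\text{for all }N, \tag{6.6}$$

where $C_*$ depends only on $(\Lambda,\varrho)$.

**Step 3 (record scales).** Put $\chi=(\log A)/(2C_*)$. Applying (6.6) with $T=8$ gives $\sigma(t)\ge ct^{2\chi}$.

Call $R$ a *record* if $\sigma(t)t^{-\chi}\le\sigma(R)R^{-\chi}$ for all $1\le t\le R$. By the last bound, there are arbitrarily large records.

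Let $R$ be a large record. Put $T=\theta R$, where $\theta^\chi=A^{-k'}$. Then $\sigma(R)\ge A^{k'}\sigma(T)$, so $T_{k'}\le R$. Also $\sigma(R)\le2\sigma(T)/\theta$, so $T$ is $(\chi,2/\theta)$-regular. Thus (6.6) applies with constants that do not depend on $R$, and it gives

$$\sigma(KR)\ge cK^{2\chi}\sigma(R)\qquad\text{for all }K\ge1.$$

Fix $K_0$ with $cK_0^\chi\ge2$. Then $(R,K_0R]$ contains a record at which the value of $\sigma(t)t^{-\chi}$ has at least doubled. Iterating, we see that every large $T$ lies in $[R,K_0R]$ for some record $R$. Such a $T$ is $(\chi,K_0^\chi)$-regular. Bounded values of $T$ are covered by enlarging $C_0$. ■

## 7 End of the proofs of the main theorems

By Proposition 6.2, the conclusions of Proposition 5.1 now hold at all large scales, with uniform constants.

**Proof of Theorem 2.2 (1°) and (2°).** The lower bound in (1°) is Proposition 6.2. The upper bound follows from $\sigma\asymp\sigma_+$ and Lemma 3.1 (2°). In particular, $\chi\le1/2$.

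The upper bounds in (2°) follow from Lemma 3.1 (3°). For the lower bounds, we have $\mathbb P(Y_T\ge c\sigma(T))\ge c$. By (3.2), the same holds for $h_T$ when $T$ is large. Both variables have nonpositive mean, so their variances are at least $c\sigma(T)^2$. ■

**Proof of Theorem 2.1.** Write $\sigma=\sigma(T)$ and $w=w(T)$. By Theorem 2.2 (1°), $\log T=o(\sigma)$ and $\log w=o(\sigma)$. In Steps 1 and 2, constants may depend on $R$ and on the compact set under consideration.

**Step 1 (a uniform bound).** Fix $R\ge1$, a dyadic number $\tau\in[8/T,2R]$, and an integer $m\ge1$. Consider the rescaled points with
$$|s|,|t|\le R,\qquad\tau\le t-s<2\tau,\qquad|x|+|y|\le m.$$
In the original coordinates, these are covered by at most $C'(m/\tau)^C$ sheared copies of the set in Proposition 5.1 (1°) at scale $\tau T$, with $K=3$. Moreover, $\sigma(\tau T)\le C'\tau^\chi\sigma$.

Hence the probability that $|Y|>u\tau^{\chi/2}m\sigma$ somewhere on this set is at most
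$$C'(m/\tau)^C\exp(-c'u\tau^{-\chi/2}m).$$
The sum over $\tau$ and $m$ tends to $0$ as $u\to\infty$, uniformly in $T$. So there is a tight family of random variables $\Xi_T\ge1$ such that

$$\Big|\mathcal L_T(s,x;t,y)+\frac{|x-y|^2}{2(t-s)}\Big|\le\Xi_T\,(t-s)^{\chi/2}(1+|x|+|y|)+o(1). \tag{7.1}$$

This holds for all $x,y$ and all $|s|,|t|\le R$ with $t-s\ge16/T$. The term $o(1)$ is deterministic and uniform, and it accounts for the prefactor of the heat kernel.

**Step 2 (equicontinuity).** The Chapman–Kolmogorov equation reads

$$e^{\sigma\mathcal L_T(s,x;t,y)}=w^2\int e^{\sigma[\mathcal L_T(s,x;r,z)+\mathcal L_T(r,z;t,y)]}\,dz. \tag{7.2}$$

Work in a compact subset of $\mathbb R^6_\uparrow$, and on the event $\{\Xi_T\le u\}$. Let $(s',x')$ be within distance $\delta$ of $(s,x)$, and put $r=s+\delta^{1/3}$.

For $|z-x|\le1$, (7.1) gives
$$|\mathcal L_T(s,x;r,z)-\mathcal L_T(s',x';r,z)|\le C'u\delta^{\chi/6}+o(1).$$
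For $|z-x|>1$, the bracket in (7.2) is at most
$$-\frac{|z-x|^2}{2\delta^{1/3}}+C'u(1+|z|),$$
whereas $\mathcal L_T(s,x;t,y)\ge-C'u$. For small $\delta$ and large $T$, this second region contributes less than half of the integral. Therefore

$$\mathcal L_T(s,x;t,y)\le\mathcal L_T(s',x';t,y)+C'u\delta^{\chi/6}+o(1).$$

Exchanging the two points gives the reverse bound. The variables $(t,y)$ are handled in the same way. Together with (7.1), this proves tightness along every sequence $T_k\to\infty$.

**Step 3 (properties of the limit).** By Skorokhod's representation, we may assume that $\mathcal L_T$ and the variables $\Xi_T$, for integer $R$, converge almost surely along a subsequence. Then (7.1) gives (3°).

The bound (7.1) also restricts the integral in (7.2) to a compact set, up to a negligible error. Laplace's principle now gives (1°). The properties in (2°) are inherited from $Y$.

The bounds on the standard deviation in (4°) follow from Theorem 2.2 (1°) and (2°), since Lemma 3.1 (3°) gives uniform integrability.

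For the last assertion, consider $Y(0,0;T,0)$ and $Y(0,wx;T,wx)$. Restrict the paths in each to stay within distance $w|x|/3$ of the respective starting point. For large $T$, the two restricted variables are independent. By (3.4), each differs from the unrestricted variable by at most $\log2$, outside an event of probability $Ce^{-c|x|^2}$. Let $T\to\infty$, and then $|x|\to\infty$. ■

**Proof of Theorem 2.2 (3°).** The upper bound follows from (3.4).

Suppose the lower bound fails. Then $B_T/w(T)\to0$ in probability along a sequence on which $\mathcal L_T\Rightarrow\mathcal L$. By Laplace's principle, $y=0$ almost surely maximizes $\mathcal L(0,0;1,y)$.

Write $\mathcal Y(x,y)=\mathcal Y(0,x;1,y)$, which is stationary in $(x,y)$. We have $\mathcal Y(0,y)-\mathcal Y(0,0)\le|y|^2/2$ for all $y$. By stationarity and continuity,

$$\mathcal Y(x,z+y)-\mathcal Y(x,z)\le|y|^2/2\qquad\text{for all }x,y,z.$$

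Subdividing $y$ into small increments shows that $\mathcal Y$ is constant in its second variable. By time reversal, it is also constant in the first. Hence $\mathcal L(0,x;1,x)=\mathcal L(0,0;1,0)$ for all $x$, which contradicts Theorem 2.1 (4°). ■

**Proof of Corollary 2.3.** Let $T=\varepsilon^{-2}$, so that $\varepsilon w(T)=\sqrt\sigma$. By Brownian scaling, the field in the corollary has the law of

$$(t,y)\longmapsto\frac1\sigma\log\Big(w(T)^2\int e^{\sigma[f(x)+\mathcal L_T(0,x;t,y)]}\,dx\Big).$$

The conclusion follows from (7.1) and Laplace's principle, as in Step 3 above. ■

## References

[1] K. S. Alexander and N. Zygouras. Subgaussian concentration and rates of convergence in directed polymers. *Electron. J. Probab.* 18 (2013).

[2] A. Auffinger and M. Damron. The scaling relation χ = 2ξ − 1 for directed polymers in a random environment. *ALEA* 10 (2013).

[3] Y. Bakhtin and K. Khanin. On global solutions of the random Hamilton–Jacobi equations and the KPZ problem. *Nonlinearity* 31 (2018).

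[4] R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: concentration and scaling relations. arXiv preprint (2023).

[5] Q. Berger, F. Caravenna, J. Clark, A. Dunlap, Y. Gu, Z. Liu, S. Nakajima, R. Sun, L.-C. Tsai, Z. Xie and N. Zygouras. The critical 2D KPZ process. arXiv:2610.31614.

[6] Q. Berger, F. Caravenna and N. Turchi. Strong disorder for stochastic heat flow and 2D directed polymers. arXiv:2508.02478.

[7] F. Caravenna, R. Sun and N. Zygouras. The two-dimensional KPZ equation in the entire subcritical regime. *Ann. Probab.* 48 (2020).

[8] F. Caravenna, R. Sun and N. Zygouras. The critical 2d stochastic heat flow. *Invent. Math.* 233 (2023).

[9] S. Chatterjee. The universal relation between scaling exponents in first-passage percolation. *Ann. of Math.* 177 (2013).

[10] W.-K. Chen. A Gaussian convexity for logarithmic moment generating function. arXiv:2311.08351.

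[11] Y.-T. Chen. Semimartingale characteristics of the two-dimensional stochastic heat equation at criticality. arXiv preprint (2025).

[12] F. Comets and V. Vargas. Majorizing multiplicative cascades for directed polymers in random media. *ALEA* 2 (2006).

[13] D. Dauvergne, J. Ortmann and B. Virág. The directed landscape. *Acta Math.* 229 (2022).

[14] A. Ehrhard. Symétrisation dans l'espace de Gauss. *Math. Scand.* 53 (1983).

[15] M. Kardar, G. Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. *Phys. Rev. Lett.* 56 (1986).

[16] H. Lacoin. New bounds for the free energy of directed polymers in dimension 1+1 and 1+2. *Comm. Math. Phys.* 294 (2010).

[17] O. Mejane. Upper bound of a volume exponent for directed polymers in a random environment. *Ann. Inst. H. Poincaré Probab. Statist.* 40 (2004).

[18] C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. *Ann. Probab.* 23 (1995).

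[19] A. Pagnani and G. Parisi. Numerical estimate of the Kardar–Parisi–Zhang universality class in (2+1) dimensions. *Phys. Rev. E* 92 (2015).

[20] G. Paouris and P. Valettas. A Gaussian small deviation inequality for convex functions. *Ann. Probab.* 46 (2018).

[21] L. D. Pitt. Positively correlated normal variables are associated. *Ann. Probab.* 10 (1982).

[22] J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. *J. Amer. Math. Soc.* 36 (2023).

[23] L.-C. Tsai. Stochastic heat flow by moments. arXiv:2410.14657.

[24] X. Wu. The KPZ equation and the directed landscape. arXiv preprint (2023).
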